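\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hi}{\mathscr{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\wick}[1]{{:}#1{:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}[1][Proof:]{\begin{trivlist}
\item[\hskip\labelsep{\bfseries #1}]}{\hfill$\square$\end{trivlist}}

\begin{document}

\title{\Large\textsc{The Hawking effect for the $P(\phi)_2$ model\\
at arbitrary coupling}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hawking \cite{Ha} predicted in 1975 that a quantum field outside a collapsing star
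becomes thermal, at a temperature fixed by the surface gravity of the resulting
black hole. The existing proofs need a linear field equation or a bounded toy
interaction. We prove the effect for the $P(\phi)_2$ model, with an arbitrary
semibounded polynomial and no restriction on the coupling, on a two-dimensional
black hole with analytic metric that is enclosed by a reflecting wall. Every state
that is regular at the horizon converges at late times to the interacting
Hartle-Hawking state, which is therefore the only regular stationary state. The same
limit is reached when the black hole forms by collapse. The main tool is a multi-time
evolution with a compactly supported cut-off. Its consistency links the Killing time
to a second time that crosses the horizon, and lets us show that no observable stays
trapped outside the black hole.
\end{abstract}

\section{Introduction}

\subsection{The need for an interacting Hawking effect}

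A black hole of surface gravity $\kappa$ is expected to drive the quantum fields
around it to the temperature $\kappa/2\pi$. For linear fields this is a theorem in
many settings, see Fredenhagen and Haag \cite{FH} and Bachelot \cite{Ba}. For the
associated equilibrium state \cite{HH}, Kay and Wald \cite{KW} proved a uniqueness
theorem and Sanders \cite{Sa} an existence theorem. These works reduce the problem to
the study of a linear wave equation. A temperature, however, should not depend on
whether the matter that feels it is free.

Much less is known with interaction. Gibbons and Perry \cite{GP} argued
perturbatively that the equilibrium state persists, and Sewell \cite{Se} derived its
temperature from axioms. Figari, H{\o}egh-Krohn and Nappi \cite{FHN} constructed it
for the $P(\phi)_2$ model on de Sitter space, see also \cite{BJM}. Dimock \cite{Di}
studied this model with variable coefficients. The Hawking effect is the further
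statement that other states \emph{approach} equilibrium, and on a black hole there is
no large symmetry group to help with it. The closest result known to us is due to
Bouvier and G\'erard \cite{BG}, who treat fermions in two dimensions with a bounded
interaction confined to a compact spatial region. For the simpler problem of a
nonlinear oscillator coupled to a heat bath, Maassen \cite{Ma} proved return to
equilibrium at weak anharmonicity. Jak\v si\'c and Pillet \cite{JP} removed the
smallness assumption for classical systems. To our knowledge, the Hawking effect has
not been proved for any local nonlinear quantum field on a black hole background.

We give such a proof. The interaction is local, unbounded, of any strength, and acts
all the way to the horizon. Our result also has limitations. Spacetime is
two-dimensional, the static metric is analytic, and the black hole sits in a box, so
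we obtain thermal equilibrium rather than a flux at infinity. We obtain no rate of
convergence.

Subsection \ref{sec:informal} describes the model informally. Section \ref{sec:def}
defines it and states our results on existence, thermalization and collapse as
Theorems \ref{thm:ex}, \ref{thm:mix} and \ref{thm:haw}. Section \ref{sec:proofs}
contains the proofs.

\subsection{The model and its multi-time description}\label{sec:informal}

The exterior of the black hole carries the metric
\begin{equation}
 g=f(r)\,dt^2-f(r)^{-1}dr^2,\qquad r_h<r<r_b .
\end{equation}
We assume that $f$ is real analytic near $[r_h,r_b]$ and positive on $(r_h,r_b]$,
with $f(r_h)=0$ and $f'(r_h)=2\kappa>0$. The $(t,r)$-parts of the Schwarzschild and
non-extremal Reissner-Nordstr\"om metrics are examples. The field obeys
$\square_g\phi+P'(\phi)=0$ and vanishes at the wall $r=r_b$. Here $P$ is any real
polynomial of degree $2d\ge2$ with positive leading coefficient. It includes the mass
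term.

The surfaces of constant $t$ never enter the black hole, but our argument has to. We
therefore use the multi-time idea of Dirac, Fock and Podolsky \cite{DFP} and Tomonaga
\cite{To}, in the form given to it by Deckert and Nickel \cite{DN}. They couple $N$
particles to one free field, smeared by a form factor supported in a ball of diameter
$\delta$. The partial Hamiltonians then commute at configurations that are space-like
with a margin $\delta$. On these configurations each particle can be given its own
time, and the evolutions can be performed in any order.

We give every point of space its own time. Pairs of points closer than $\delta$ can
then no longer be excluded. However, their measure is $O(\delta)$, and we keep the
interaction density bounded by $C\delta^{-1/8}$. The consistency condition thus holds
up to an error that vanishes in operator norm as $\delta\to0$.

\paragraph{Mathematical challenges.} Three points need attention.
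\begin{enumerate}
\item Without a small parameter, no decay estimate for the interacting field is
available. Observables that remain outside the black hole forever have to be excluded
by a structural argument.
\item The thermal property needs a cut-off that is invariant under the Killing flow.
Crossing the horizon needs a cut-off adapted to another time. The two must be compared
in real time.
\item The Hamiltonian of the second time is time-dependent. We have to continue its
evolution to complex times with bounds that are uniform in the cut-off.
\end{enumerate}

\section{Definition of the model and main results}\label{sec:def}

\paragraph{Background.} We choose the unit of length so that $\kappa=1$. Hawking's
inverse temperature is then $2\pi$. With $x=\int_{r_b}^r dr'/f(r')$, define
coordinates $z=(\tau,\sigma)$ by
\begin{equation}
 X^\pm:=e^{x\pm t}=\tan\frac{\sigma\pm\tau}{2},\qquad
 q:=X^+X^-=\frac{\cos\tau-\cos\sigma}{\cos\tau+\cos\sigma}.
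\end{equation}
The function $q=e^{2x}$ is an analytic coordinate near $[r_h,r_b]$ and maps this
interval onto $[0,1]$. The function $w(q):=f/q$ is analytic and positive near $[0,1]$,
and
\begin{equation}
 g=h\,(d\tau^2-d\sigma^2),\qquad h=\frac{w(q)}{(\cos\tau+\cos\sigma)^2}.
\end{equation}
The exterior is the triangle $\mathcal W=\{|\tau|<\sigma<\pi/2\}$. The Killing flow
$b_t$ acts by $X^\pm\mapsto e^{\pm t}X^\pm$, and its generator at $\tau=0$ is
$\sin\sigma\,\partial_\tau$. For small $\eta\in(0,\pi/4)$ the metric extends to
\[
 \mathcal D=\{|\sigma|\le\pi/2,\ |\tau|\le\max(\eta,\sigma),\ |\tau|<\pi/2\}.
\]
The region $\tau>|\sigma|$ is the interior of the black hole, and $\tau<-|\sigma|$ is
that of the white hole.

\paragraph{Field operator.} Let $\Hi$ be the Fock space over $\ell^2(\mathbb N)$, with
vacuum $\Omega_0$ and $H_0=\sum_{j\ge1}j\,a_j^*a_j$. Write $\phi[u]=a(u)+a^*(u)$. The
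massless Dirichlet field on the strip $|\sigma|<\pi/2$ is the distribution
\begin{equation}\label{eq:field}
 \phi(z)=\phi[e_z],\qquad e_z(j)=(\pi j)^{-1/2}e^{ij\tau}\sin j(\sigma+\tfrac\pi2).
\end{equation}
At space-like separation it commutes and has the two-point function
\begin{equation}\label{eq:two}
 \frac1{4\pi}\log\frac{(1-X^+X'^-)(1-X^-X'^+)}{(X^+-X'^+)(X^--X'^-)} .
\end{equation}
Let $\Ra(O)$ be the von Neumann algebra generated by the field in an open set $O$. For
an open interval $I$, let $\Ra(I)$ be the algebra of the double cone spanned by
$\{0\}\times I$. It is generated by the Cauchy data in $I$, so it is additive in $I$.
The algebra $\M$ of the exterior is generated by all $\Ra(I)$ with
$\bar I\subset(0,\pi/2)$.

By \eqref{eq:field}, $\phi(z)$ is the integral of a chiral $U(1)$ current over an arc.
In this picture $\M$ is the algebra of a half circle and $b_t$ is the dilation group
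of that half circle. The following facts are therefore known \cite{BS,GF}. The algebra
$\M$ is a factor, and $\Omega_0$ is cyclic and separating for it. The modular operator
is $e^{-2\pi L_0}$, where $L_0\Omega_0=0$ and
$\alpha^0_t:=\mathrm{Ad}\,e^{itL_0}$ maps $\phi(z)$ to $\phi(b_tz)$. The modular
conjugation satisfies $J\phi(z)J=\phi(-z)$.

We call a state on $\M$ \emph{regular} if it is normal, i.e., given by a density
matrix on $\Hi$. This expresses that it extends across the horizon with the
short-distance structure of the vacuum.

\paragraph{Interaction with cut-off.} Colons denote Wick ordering with respect to
$\Omega_0$. Near the diagonal, \eqref{eq:two} equals
$-\frac1{2\pi}\log(\text{geodesic distance})+\gamma+o(1)$, where
\begin{equation}
 \gamma=\tfrac1{4\pi}\log(4h\cos^2\sigma)=\tfrac1{4\pi}\log\big(w(q)(1-q)^2\big).
\end{equation}
The covariantly ordered interaction density is thus $\sum_nc_n(z)\wick{\phi(z)^n}$,
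with
\begin{equation}\label{eq:c}
 \sum_{n=0}^{2d}c_n(z)y^n=h(z)\,e^{\frac12\gamma(z)\partial_y^2}P(y).
\end{equation}
The forms $c_n\,d\tau\wedge d\sigma$ are invariant under $b_t$, and $c_n(-z)=c_n(z)$.
Put $\ell(\sigma)=1+|\log\cos\sigma|$. After decreasing $\eta$, the explicit formulas
give the following bounds.
\begin{itemize}
\item[(c1)] $|c_n|\le C\ell^d$ on compact subsets of $\mathcal D$.
\item[(c2)] $c_n(\zeta,\sigma)$ is holomorphic in $\zeta$ near the disc
$|\zeta|\le\eta$. There $|c_n|\le C\ell^d$, $C^{-1}\le|c_{2d}|\le C$ and
$|\arg c_{2d}|\le\pi/8$.
\item[(c3)] For $s\ge0$, the function $c_n(is,\sigma)$ is real. Both it and its
$s$-derivative are bounded by $Ce^{-2s}(1+s)^d\ell^d$, and
$c_{2d}(is,\sigma)\ge C^{-1}e^{-2s}$.
\end{itemize}
Here and below, $\delta>0$ is small and $C$ denotes constants independent of $\delta$.

Fix an even probability density $\rho\in C_c^\infty(-1,1)$ and put
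$\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$. Let $\phi_\delta$ be the convolution of
$\phi$ with $\rho_\delta$ in the variable $\sigma$. With $R=\delta^{-1/(20d)}$ and
$T_n(y)=(R\sin(y/R))^n$, define
\begin{equation}
 \V_\delta(z)=1_{\{|\sigma|<\pi/2-2\delta\}}\sum_nc_n(z)\,\wick{T_n(\phi_\delta(z))},
 \qquad
 Q_\delta=\int_{2\delta}^{\pi/2}\sin\sigma\;\V_\delta(0,\sigma)\,d\sigma .
\end{equation}
The variance of $\phi_\delta(z)$ is at most $C|\log\delta|$, and $T_n$ is a
trigonometric polynomial with frequencies at most $2d/R$. Hence
\begin{equation}\label{eq:norm}
 \|\V_\delta(z)\|\le CR^{2d}|\log\delta|^d\le C\delta^{-1/8}
\end{equation}
on compact subsets of $\mathcal D$. The operator $Q_\delta\in\M$ is a cut-off version
of the interaction energy $\int f\,P(\phi)\,dx$ of the exterior.

\paragraph{Multi-time evolution.} An assignment of times to the points of space is a
function $\Sigma$ on $[-\pi/2,\pi/2]$. We identify it with its graph
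$\tau=\Sigma(\sigma)$.

\begin{definition}[Evolution along a path]
A \emph{path} is a family $\lambda\mapsto\Sigma^\lambda$ of graphs in a compact subset
of $\mathcal D$ that is piecewise $C^1$ in the supremum norm and has a common Lipschitz
constant $v<1$. Its propagator $U_\delta$ solves
\begin{equation}\label{eq:mt}
 i\partial_\lambda U_\delta=K(\lambda)U_\delta,\qquad
 K(\lambda)=\int\partial_\lambda\Sigma^\lambda(\sigma)\,
 \V_\delta(\Sigma^\lambda(\sigma),\sigma)\,d\sigma ,
\end{equation}
with initial value $1$.
\end{definition}

The generator is bounded and piecewise strongly continuous, so $U_\delta$ is given by
the Dyson series. Two families of surfaces will be important. The first consists of
the constant functions $\Sigma_\tau\equiv\tau$. The second is
\begin{equation}
 \Gamma_t(\sigma)=\arcsin\big(\tanh t\,\sin\max(\sigma,0)\big),
\end{equation}
obtained by moving the right half of $\Sigma_0$ with $b_t$. Its Lipschitz constant is
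$|\tanh t|$.

The first theorem removes the cut-off. It follows the approach of \cite{FHN,KL,DJP},
and we claim no novelty for its method.

\begin{theorem}[Existence]\label{thm:ex}
As $\delta\to0$, the groups $e^{it(L_0+Q_\delta)}$ converge strongly to a unitary
group $e^{itG}$, which implements automorphisms $\alpha_t$ of $\M$. The vectors
$e^{-\pi(L_0+Q_\delta)}\Omega_0$ converge to a vector $\Omega$ that is cyclic and
separating for $\M$. The state
$\omega=\langle\Omega,\cdot\,\Omega\rangle/\|\Omega\|^2$ is a KMS state for $\alpha$
at inverse temperature $2\pi$.
\end{theorem}

We call $\omega$ the interacting Hartle-Hawking state. Our main result is that it
attracts all regular states.

\begin{theorem}[Thermalization and uniqueness]\label{thm:mix}
For every regular state $\omega'$ and every $A\in\M$,
\begin{equation}
 \lim_{t\to\pm\infty}\omega'(\alpha_t(A))=\omega(A).
\end{equation}
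In particular, $\omega$ is the only regular state that is invariant under $\alpha$.
\end{theorem}

The last theorem concerns a black hole that has not always existed.

\begin{definition}[Collapse]
Let $\tau_0<0$. A \emph{collapse background} is a metric
$\tilde h\,(d\tau^2-d\sigma^2)$ on
$\{|\sigma|\le\pi/2,\ \tau_0\le\tau\le\max(\eta,\sigma),\ \tau<\pi/2\}$, where
$\tilde h$ is smooth and positive and equals $h$ for $\eta\le\tau\le\sigma$. The
coefficients $\tilde c_n$, the paths and the propagators $\tilde U_\delta$ are defined
as above, with $\tilde h$ in place of $h$ and
$\tilde\gamma=\frac1{4\pi}\log(4\tilde h\cos^2\sigma)$.
\end{definition}

The left wall now plays the role of the centre of the star, and the line $\tau=\sigma$
is the event horizon. Before the time $\eta$ the metric is arbitrary and may, for
instance, start out flat. For $\bar I\subset(0,\pi/2)$ and large $t$, the surface
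$\max(\eta,\Gamma_t)$ contains $b_t(\{0\}\times I)$. On it, the observable
$A\in\Ra(I)$ at Killing time $t$ is represented by $\alpha^0_t(A)$.

\begin{theorem}[Hawking effect]\label{thm:haw}
Consider any collapse background and any unit vector $\psi\in\Hi$. Let
$\psi_{\delta,t}=\tilde U_\delta\psi$ be its evolution along a path from
$\Sigma_{\tau_0}$ to $\max(\eta,\Gamma_t)$ that does not depend on $\delta$. Then, for
$\bar I\subset(0,\pi/2)$ and $A\in\Ra(I)$,
\begin{equation}
 \lim_{t\to\infty}\ \limsup_{\delta\to0}\
 \big|\langle\psi_{\delta,t},\alpha^0_t(A)\psi_{\delta,t}\rangle-\omega(A)\big|=0 .
\end{equation}
\end{theorem}

The statement covers every limit point of the cut-off dynamics. The late-time state
depends neither on the initial state nor on the history of the collapse.

\section{Proofs}\label{sec:proofs}

\subsection{Strategy of proof for thermalization}

If Theorem \ref{thm:mix} fails, there is a non-trivial $B\in\M$ that is a limit of
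very late observables and also of very early ones. Late observables are space-like to
the interior of the black hole, and early ones to that of the white hole. Modular
theory provides a mirror image $B'\in\M'$ with $B'\Omega=B\Omega$. Both $B$ and $B'$
commute with any observable $F(\tau)$ inside the black hole, so
\[
 (B-B')F(\tau)\Omega=0 .
\]
The left-hand side is the boundary value of a holomorphic function of $\tau$. The
identity therefore persists at $\tau=0$, where $F$ lies \emph{outside} the black hole,
and there it implies $[B,F]=0$. Repeating the step moves $F$ out to the wall, so $B$
is a multiple of the identity after all.

The use of analyticity is of Reeh-Schlieder type, compare \cite{SVW}. Deducing mixing
from the fact that the radiation determines the system is reminiscent of the classical
argument in \cite{JP}. The multi-time evolution is what allows us to compare the two
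times $t$ and $\tau$.

\subsection{Dynamics of the single-time equations}

We realize $\Hi$ as the $L^2$ space of the Gaussian field $\varphi=\phi(0,\cdot)$,
with $\Omega_0=1$. For a family $k=(k_0,\dots,k_{2d})$ of functions of $\sigma$, put
$\|k\|=\max_n\sup\ell^{-d}|k_n|$ and
\[
 \sV_\delta[k]=\sum_n\int_{|\sigma|<\pi/2-2\delta}
 k_n\,\wick{T_n(\phi_\delta(0,\sigma))}\,d\sigma,\qquad
 \sV[k]=\sum_n\int k_n\,\wick{\varphi^n}\,d\sigma .
\]
The next lemma adapts Nelson's stability estimate \cite{Si} to our cut-off.

\begin{lemma}\label{lem:nelson}
There are $\epsilon,m>0$ such that the following hold, with $p\ge2$ arbitrary.
\begin{enumerate}
\item[i)] $\|\sV[k]\|_p\le Cp^{d+1}\|k\|$ and
$\|\sV_\delta[k]-\sV[k]\|_p\le Cp^{d+1}\delta^\epsilon\|k\|$.
\item[ii)] Let $Y_\delta,Y$ be real random variables with
$Y_\delta\ge-C|\log\delta|^m$ and $\|Y_\delta-Y\|_p\le Cp^{d+1}\delta^\epsilon$ for
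all $p\ge2$. Then $e^{-Y_\delta}$ is bounded in every $L^p$, in terms of these
constants only, and converges there to $e^{-Y}$.
\item[iii)] Let $k$ be real, with $|k_n|\le\Lambda\ell^dk_{2d}$ for $n<2d$ and some
$\Lambda\ge1$. Then $\sV_\delta[k]\ge-C\Lambda^{2d}\|k\|\,|\log\delta|^m$. Moreover,
$H_0+\sV_\delta[k]$ has a lower bound that depends only on bounds for $\Lambda$ and
$\|k\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=\phi_\delta(0,\sigma)$, with variance $c\le C|\log\delta|$, and let
$\mathsf s=R\sin(y/R)$. Wick ordering is the operator $e^{-c\partial_y^2/2}$, and
\[
 \partial_y^2\mathsf s^n=n(n-1)\mathsf s^{n-2}-n^2R^{-2}\mathsf s^n .
\]
Thus $\wick{T_n(y)}$ is a polynomial of degree $n$ in $\mathsf s$ with leading
coefficient at least $1$. By Duhamel's formula, its coefficients differ from those of
$e^{-c\partial_{\mathsf s}^2/2}\mathsf s^n$ by at most $CR^{-2}(1+c)^{2d+1}$.

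\emph{i)} Since $|\mathsf s|\le|y|$ and $|\mathsf s-y|\le|y|^3R^{-2}$, we have
\[
 |\wick{T_n(y)}-\wick{y^n}|\le CR^{-2}(1+c)^{2d+1}(1+|y|)^{2d+2}.
\]
The right-hand side has $L^p$ norm at most $Cp^{d+1}\delta^\epsilon$. It remains to
treat the Wick powers. The covariance of $\varphi$ is
$\mathsf C=\frac1{2\pi}\log|\cos\frac{\sigma+\sigma'}2/\sin\frac{\sigma-\sigma'}2|$.
It lies in every $L^p$ with $p<\infty$, as does $\ell$. Smearing either argument with
$\rho_\delta$, or removing the strips of width $2\delta$ at the walls, changes it in
each of these norms by a positive power of $\delta$. Apply H\"older's inequality to
$\|\int k_n\wick{\varphi^n}\|_2^2=n!\iint\bar k_n(\sigma)k_n(\sigma')\mathsf C^n$ and
to its smeared versions. This gives the claim for $p=2$. The bound
$\|\cdot\|_p\le p^{n/2}\|\cdot\|_2$ for Wick polynomials of degree $n$ \cite{Si} gives
the rest.

\emph{ii)} For large $M$, choose $\delta'$ with $C|\log\delta'|^m=M-1$. If
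$\delta\ge\delta'$, then $Y_\delta\ge-M$. Otherwise
\[
 \mathbb P(Y_\delta<-M)\le\mathbb P(|Y_\delta-Y_{\delta'}|>1)
 \le(2Cp^{d+1}\delta'^\epsilon)^p .
\]
Choosing $p$ so that the bracket equals $e^{-1}$ gives a bound
$\exp(-C^{-1}e^{M^{1/m}/C})$. Hence all moments of $e^{-Y_\delta}$ are uniformly
bounded, and convergence follows from convergence in probability.

\emph{iii)} On the range of integration, $\ell\le C|\log\delta|$. The integrand is a
polynomial in $\mathsf s$ with leading coefficient at least $k_{2d}$ and other
coefficients at most $C\Lambda|\log\delta|^{2d}k_{2d}$ in modulus. This gives the first
bound, with $m=4d^2$. The second follows from i), ii) and the inequality
$H_0+Y\ge-\log\|e^{-Y}\|_2$. The latter is a form of the logarithmic Sobolev
inequality \cite{Gr}, since $H_0$ dominates the number operator.
\end{proof}

The Hamiltonian for the time $\tau$ is
\[
 H_\delta(\zeta)=H_0+V_\delta(\zeta),\qquad
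 V_\delta(\zeta)=\sV_\delta[c(\zeta,\cdot)] .
\]
We denote its propagator by $\hat U_\delta(\tau',\tau)$. The propagator \eqref{eq:mt}
along the constant surfaces from $\Sigma_0$ to $\Sigma_\tau$ is
$e^{i\tau H_0}\hat U_\delta(\tau,0)$. For a bounded operator $F$ and $|\tau|\le\eta$,
we set
\begin{equation}
 F_\delta(\tau)=\hat U_\delta(0,\tau)\,F\,\hat U_\delta(\tau,0).
\end{equation}
Limit points will always be taken in the weak operator topology as $\delta\to0$.

\begin{proof}[Proof of Theorem \ref{thm:ex}:]
\emph{Step 1: The Euclidean vector.} Let $\Phi$ be the Gaussian field on the strip
$\{(s,\sigma):|\sigma|<\pi/2\}$ whose covariance is the Dirichlet Green function
$\mathsf G$. The map $\xi=\tan\frac{\sigma+is}2$ identifies the strip with the unit
disc, where $\mathsf G=\frac1{2\pi}\log|(1-\xi\bar\xi')/(\xi-\xi')|$. This is the
continuation of \eqref{eq:two}, both under $\tau=is$ and under $t=i\theta$. The law of
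$\Phi$ is invariant under the translations $\mathsf T_s$ of the strip and under the
rotations $\mathsf R_\theta$ of the disc. We identify $\varphi$ with $\Phi|_{s=0}$ and
write $\E_0$ for the conditional expectation given $\varphi$. For $0\le s\le\eta$, put
\[
 Y_\delta(s)=\int_0^\infty V_\delta(is+is')\circ\mathsf T_{s'}\,ds',\qquad
 Y'_\delta=\int_0^\pi Q_\delta\circ\mathsf R_\theta\,d\theta .
\]
By (c3), Minkowski's inequality and parts i) and iii) of Lemma \ref{lem:nelson}, both
families satisfy the hypotheses of part ii), uniformly in $s$. The interval
$(0,2\delta)$ omitted in $Q_\delta$ is harmless, because $\sin\sigma\le2\delta$ there.
By (c3) and part i), the limit of $Y_\delta(s)$ is continuous in $s$ in every $L^p$.

The limits of $Y_\delta(0)$ and $Y'_\delta$ coincide. Indeed, the measures
$c_n(is,\sigma)\,ds\,d\sigma$ are rotation invariant, and
$\partial_\theta=\sin\sigma\,\partial_s$ at $s=0$. So, for every test function $u$,
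both limits have the scalar product
$\sum_n\int_{s>0}c_n(is,\sigma)(\mathsf Gu)^n\,ds\,d\sigma$ with $\wick{e^{\Phi(u)}}$,
and these vectors are total. Call the common limit $Y$, and set
$\Omega=\E_0e^{-Y}\neq0$. We have shown that, in norm,
\begin{equation}\label{eq:xi}
 \E_0e^{-Y'_\delta}\to\Omega\quad(\delta\to0),\qquad
 \Xi_\delta(s):=\E_0e^{-Y_\delta(s)}\to\Omega\quad\big((s,\delta)\to0\big),
\end{equation}
and that $\Xi_\delta(s)$ is uniformly bounded.

\emph{Step 2: The modular group.} We use Araki's perturbation theorem in the form of
\cite[Section 5]{DJP}. For bounded self-adjoint $Q_\delta\in\M$, the vector
$\Omega_\delta=e^{-\pi(L_0+Q_\delta)}\Omega_0$ exists, lies in the natural cone of
$\Omega_0$, and is given by its convergent Dyson expansion. The relative modular
operator is $\Delta_\delta:=\Delta_{\Omega_\delta,\Omega_0}=e^{-2\pi(L_0+Q_\delta)}$.

We have the Feynman-Kac formula $\Omega_\delta=\E_0e^{-Y'_\delta}$, as in
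\cite{FHN,KL}. To verify it, expand both sides in powers of $Q_\delta$ and test against
the vectors $e^{i\varphi(u)}\Omega_0$. Since $Q_\delta$ is an integral of Weyl
operators, every term is a Gaussian expression. The terms agree because $\mathsf G$ is
the continuation of \eqref{eq:two}. Hence $\Omega_\delta\to\Omega$, and $\Omega$ lies
in the natural cone.

Let $\Delta=\Delta_{\Omega,\Omega_0}$. For $A\in\M$,
\[
 \Delta_\delta^{1/2}A\Omega_0=JA^*\Omega_\delta\ \longrightarrow\
 JA^*\Omega=\Delta^{1/2}A\Omega_0 .
\]
As $\M\Omega_0$ is a core for $\Delta^{1/2}$, this gives strong resolvent convergence.
The norm $\|(\log\Delta_\delta)\Omega_0\|=2\pi\|Q_\delta\Omega_0\|$ is bounded by Lemma
\ref{lem:nelson}, so $\Omega_0\perp\ker\Delta$. This kernel is the range of $1-\Pi$,
where $\Pi\in\M$ is the support projection of $\omega$. Since $\Omega_0$ is separating,
$\Pi=1$. Thus $\Omega$ is separating, and it is cyclic because $J\Omega=\Omega$.

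Now $\Delta$ is injective, so $\Delta_\delta^{-it/2\pi}$ converges strongly to
$e^{itG}:=\Delta^{-it/2\pi}$. On $\M$, the group $\Delta^{is}$ implements the modular
group of $\omega$ \cite{Ta}. This gives the KMS property.
\end{proof}

We shall also need the analyticity announced in the strategy.

\begin{lemma}\label{lem:ana}
Let $F$ and $Z$ be bounded operators. Suppose that $ZF_\delta(\tau)\Omega\to0$ weakly
for every $\tau$ in a non-empty open subinterval of $(-\eta/2,\eta/2)$. Then
$ZF\Omega=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Complex times.} For $\zeta,\zeta'$ in the disc of (c2) with
$\mathrm{Im}\,\zeta'\le\mathrm{Im}\,\zeta$, define $\hat U_\delta(\zeta',\zeta)$ by the
Dyson series along a contour with non-increasing imaginary part. It is strongly
continuous, independent of the contour, and holomorphic for
$\mathrm{Im}\,\zeta'<\mathrm{Im}\,\zeta$. Indeed, with $\min(H_0,n)$ in place of $H_0$
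we are solving a holomorphic linear ODE, and the series converge boundedly and
strongly as $n\to\infty$. On the imaginary axis, the Feynman-Kac-Nelson formula
\cite{Si} reads
\begin{equation}\label{eq:fk}
 \hat U_\delta(is,is')\psi=\E_0\Big[e^{-\int_s^{s'}V_\delta(is'')\circ
 \mathsf T_{s''-s}\,ds''}\ \psi\circ\mathsf T_{s'-s}\Big],\qquad s\le s' .
\end{equation}
With the Markov property it gives $\hat U_\delta(is,i\eta)\Xi_\delta(\eta)=\Xi_\delta(s)$.
On the rectangle $|\mathrm{Re}\,\zeta|\le\eta/2$, $0\le\mathrm{Im}\,\zeta\le\eta/2$,
define
\[
 \Psi_\delta(\zeta)=\hat U_\delta(0,\zeta)\,F\,\hat U_\delta(\zeta,i\eta)\,
 \Xi_\delta(\eta).
\]
This function is continuous, and holomorphic in the interior. For real $\tau$ it equals
$F_\delta(\tau)\Xi_\delta(0)$.

\emph{Step 2: A uniform bound.} By (c2) and Lemma \ref{lem:nelson} iii), applied to
$k=\mathrm{Re}(e^{i\vartheta}c(\zeta,\cdot))/\cos\vartheta$,
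\[
 \mathrm{Re}\big(e^{i\vartheta}H_\delta(\zeta)\big)\ge-C
 \qquad\text{for }|\vartheta|\le\pi/4,\ |\zeta|\le\eta .
\]
Along a segment with direction $-ie^{i\vartheta}$, the evolution equation is
$\dot\psi=-e^{i\vartheta}H_\delta\psi$. The propagator of such a segment is therefore
bounded uniformly in $\delta$. This applies to the segment from $i\eta$ to $\zeta$ and
to the vertical one from $\zeta$ to $\mathrm{Re}\,\zeta$. From there to $0$ the
evolution is unitary. Hence $\|\Psi_\delta(\zeta)\|\le C$.

\emph{Step 3: Continuation.} Fix $\chi\in\Hi$. The subharmonic functions
$\log|\langle\chi,Z\Psi_\delta(\zeta)\rangle|$ are uniformly bounded above. By
\eqref{eq:xi} and the hypothesis, they tend to $-\infty$ on a boundary interval of
positive harmonic measure. By Fatou's lemma, $\langle\chi,Z\Psi_\delta(is)\rangle\to0$
as $\delta\to0$, for each $0<s<\eta/2$.

Finally, $\Psi_\delta(is)=\hat U_\delta(0,is)F\Xi_\delta(s)$. For $\chi'\in L^\infty$,
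formula \eqref{eq:fk} and Lemma \ref{lem:nelson} give
\[
 |\langle\chi',(\hat U_\delta(0,is)-e^{-sH_0})\psi\rangle|
 \le Cs\|\chi'\|_\infty\|\psi\| .
\]
Together with \eqref{eq:xi} and Step 2, this shows that $\Psi_\delta(is)\to F\Omega$
weakly as $(s,\delta)\to0$. Therefore $\langle\chi,ZF\Omega\rangle=0$.
\end{proof}

\subsection{Consistency of the multi-time evolution}

The following lemma is our version of the consistency condition of \cite{DN}.

\begin{lemma}\label{lem:cons}
The following statements hold for small $\delta$, also on a collapse background.
\begin{enumerate}
\item[i)] The propagators along two paths with the same end surfaces differ by at most
$C\delta^{3/4}$ in norm.
\item[ii)] If a path leaves a neighbourhood of a compact arc fixed, then its propagator
commutes with $\Ra(O)$, where $O$ is the double cone spanned by the arc.
\item[iii)] If the moving points of a path stay in a compact subset of an open set $O$,
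then its propagator lies in $\Ra(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\V_\delta(z)$ is localized within distance $\delta$ of $z$. This proves
iii). It also proves ii), because the moving points are space-like to $O$ with a margin
independent of $\delta$.

For i), parametrize both paths by $\lambda\in[0,1]$ in a $C^1$ way, and let
$\Sigma^{\lambda,\nu}$, $\nu\in[0,1]$, be their linear interpolation. These graphs
remain in the domain and have a common Lipschitz constant $v<1$. Let $K_\lambda$ and
$K_\nu$ be the generators \eqref{eq:mt} in the two directions. We may assume that
$\V_\delta$ is differentiable in $\tau$ in norm. To achieve this, average the operators
$\wick{T_n(\phi_\delta)}$ over a $\tau$-interval much shorter than $\delta$, and remove
the average at the end by a strong limit. Then
\[
 \partial_\nu K_\lambda=\int\big(\partial_\nu\partial_\lambda\Sigma\;\V_\delta
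 +\partial_\lambda\Sigma\,\partial_\nu\Sigma\;\partial_\tau\V_\delta\big)d\sigma
 =\partial_\lambda K_\nu ,
\]
and $K_\nu=0$ at $\lambda=0,1$. Let $U(\lambda',\lambda)$ be the propagator at fixed
$\nu$. Duhamel's formula and an integration by parts give
\[
 \partial_\nu U(1,0)=-\int_0^1U(1,\lambda)\,[K_\lambda,K_\nu]\,U(\lambda,0)\,d\lambda .
\]
Two densities on the same graph commute unless $|\sigma-\sigma'|\le C\delta/(1-v)$. By
\eqref{eq:norm}, $\|[K_\lambda,K_\nu]\|\le C\delta\cdot\delta^{-1/4}$.
\end{proof}

Next we identify the Killing evolution as a multi-time evolution. Put
$W(t)=e^{itL_0}e^{-itG}$, so that
\begin{equation}\label{eq:alpha}
 \alpha_t(A)=W(t)^*\alpha^0_t(A)W(t).
\end{equation}

\begin{lemma}\label{lem:kill}
The propagator $U_\delta(\Gamma_t)$ along $\lambda\mapsto\Gamma_\lambda$, from
$\lambda=0$ to $\lambda=t$, converges strongly to $W(t)$.
\end{lemma}

\begin{proof}
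The unitaries $W_\delta(\lambda)=e^{i\lambda L_0}e^{-i\lambda(L_0+Q_\delta)}$ converge
strongly to $W(\lambda)$. A weakly convergent family of unitaries with unitary limit
converges strongly. It thus suffices to show that $U_\delta(\Gamma_t)-W_\delta(t)\to0$
weakly.

\emph{Step 1: The generators.} The generator of $W_\delta$ is
$K'(\lambda)=\alpha^0_\lambda(Q_\delta)$. The forms $c_n\,d\tau\wedge d\sigma$ and the
Wick ordering are invariant under the Killing flow. So $K'(\lambda)$ is the same
integral over $\Gamma_\lambda$ as $K(\lambda)$, up to two changes. First, the range of
integration changes by a set of measure $O(\delta)$, which costs $O(\delta^{7/8})$ in
norm. Second, $\phi_\delta(z)=\phi[u_z]$ is replaced by $\phi[u'_z]$, where
\[
 u'_z=\int\rho_\delta(\sigma'-\sigma'')\,e_{b_\lambda(0,\sigma'')}\,d\sigma''
 \qquad\text{for }z=b_\lambda(0,\sigma').
\]
Both $u_z$ and $u'_z$ have squared norm at most $C|\log\delta|$. Both are averages of
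$e_{z'}$ over points with $|z'-z|\le C\delta$. By \eqref{eq:field},
\[
 \|H_0^{-1/2}(e_z-e_{z'})\|^2\le C\sum_jj^{-2}\min(j|z-z'|,1)^2\le C|z-z'| .
\]
So $\dot u:=u'_z-u_z$ satisfies $\|H_0^{-1/2}\dot u\|\le C\delta^{1/2}$. Along
$u=u_z+\nu\dot u$, as forms on the domain of the square root of the number operator,
\begin{equation}\label{eq:der}
 \partial_\nu\wick{T_n(\phi[u])}
 =a^*(\dot u)\,\wick{T_n'(\phi[u])}+\wick{T_n'(\phi[u])}\,a(\dot u).
\end{equation}
The operators $c_n\wick{T_n'(\phi[u])}$ also obey the bound \eqref{eq:norm}. The Dyson
series of both evolutions converge in the graph norm of the domain just mentioned, so
both evolutions preserve it.

\emph{Step 2: Annihilation operators.} By \eqref{eq:field} and Parseval's identity,
$\langle\dot u,e_{(\tau,\sigma)}\rangle=y_+(\tau+\sigma)+y_-(\tau-\sigma)$, where the
periodic functions $y_\pm$ have $L^2$ norm at most $C\delta^{1/2}$. On each
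$\Gamma_\lambda$, the functions $\tau\pm\sigma$ are bi-Lipschitz coordinates. Hence
$|\langle\dot u,u_{z'}\rangle|$ and $|\langle\dot u,u'_{z'}\rangle|$ have integral at
most $C\delta^{1/2}$ over $z'\in\Gamma_\lambda$. Since
$[a(\dot u),\wick{T_n(\phi[u])}]=\langle\dot u,u\rangle\wick{T'_n(\phi[u])}$, the
commutator of $a(\dot u)$ with either generator has norm at most $C\delta^{3/8}$. By
Duhamel's formula, the same holds for its commutator with either propagator.

For $\psi\in\mathrm{dom}(H_0^{1/2})$ we also have
$\|a(\dot u)\psi\|\le\|H_0^{-1/2}\dot u\|\,\|H_0^{1/2}\psi\|$. Therefore, if $\chi$
and $\psi$ lie in this domain, the vectors
$\chi_\lambda=U_\delta(\Gamma_\lambda)U_\delta(\Gamma_t)^*\chi$ and
$\psi_\lambda=W_\delta(\lambda)\psi$ satisfy
\[
 \|a(\dot u)\chi_\lambda\|+\|a(\dot u)\psi_\lambda\|\le C\delta^{3/8}.
\]

\emph{Step 3.} Combining this with \eqref{eq:der}, we obtain
\[
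 |\langle\chi,(W_\delta(t)-U_\delta(\Gamma_t))\psi\rangle|
 =\Big|\int_0^t\langle\chi_\lambda,(K-K')(\lambda)\psi_\lambda\rangle\,d\lambda\Big|
 \le C\delta^{1/4}.
\]
\end{proof}

The two lemmas locate the observables of the time $\tau$ relative to those of the time
$t$.

\begin{lemma}\label{lem:loc}
Let $F\in\Ra(I)$ and $|\tau|\le\eta$. Let $O$ be the open double cone spanned by an arc
of $\Gamma_t$ that does not touch the walls. If $\{\tau\}\times\bar I\subset O$, then
every limit point of $F_\delta(\tau)$ lies in $W(t)^*\Ra(O)W(t)$.
\end{lemma}

\begin{proof}
Let $I_1$ be a compact neighbourhood of $\bar I$ and let $|\tanh t|<v<1$. Define
$\Sigma'(\sigma)$ as the median of $\Gamma_t(\sigma)$ and the two numbers
$\tau\pm v\,\mathrm{dist}(\sigma,I_1)$. This function has Lipschitz constant at most
$v$, lies between $\Gamma_t$ and $\Sigma_\tau$, and equals $\tau$ on $I_1$.

The end points of the arc, and the points of $\Gamma_t$ beyond them, are space-like to
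$\{\tau\}\times\bar I$. So, for $v$ close to $1$ and $I_1$ close to $\bar I$, we have
$\Sigma'=\Gamma_t$ outside a compact part of the arc. The region between these two
graphs then lies in a compact subset of $O$.

Go from $\Sigma_0$ to $\Gamma_t$ as in Lemma \ref{lem:kill}, then linearly to
$\Sigma'$, and then linearly to $\Sigma_\tau$. Call the three propagators
$U_1,U_2,U_3$. By Lemma \ref{lem:cons},
\[
 e^{i\tau H_0}\hat U_\delta(\tau,0)=U_3U_2U_1+O(\delta^{3/4}).
\]
By the same lemma, $U_2\in\Ra(O)$, and $U_3$ commutes with
$F^0:=e^{i\tau H_0}Fe^{-i\tau H_0}\in\Ra(O)$. Hence
\[
 F_\delta(\tau)=U_1^*\,(U_2^*F^0U_2)\,U_1+O(\delta^{3/4}).
\]
The bracket is bounded in $\Ra(O)$, and $U_1\to W(t)$ strongly.
\end{proof}

\subsection{Thermalization and uniqueness}

Let $\F_\pm$ be the set of all limit points of $F_\delta(\tau)$ with
$0<\pm\tau\le\eta/2$, $F\in\Ra(I)$ and $\bar I\subset(-|\tau|,|\tau|)$. These are
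observables inside the black hole and the white hole, respectively. Both sets are
closed under adjoints. From $JH_\delta(\tau)J=H_\delta(-\tau)$ we get
$JF_\delta(\tau)J=(JFJ)_\delta(-\tau)$, and therefore $J\F_+J=\F_-$. The observables
trapped outside form the $\alpha$-invariant von Neumann algebra
\[
 \T=\{B\in\M:\ \alpha_t(B)\text{ commutes with }\F_+\cup\F_-\text{ for all }t\}.
\]

\begin{lemma}\label{lem:trap}
$\T=\C1$.
\end{lemma}

\begin{proof}
\emph{Step 1: A criterion.} Let $F\in\M$. Suppose that, for all $\tau$ in a non-empty
open subinterval of $(-\eta/2,\eta/2)$, every limit point $\bar F$ of $F_\delta(\tau)$
commutes with $\T$ and with $J\T J$. We claim that $F$ commutes with $\T$.

It suffices to consider $B\in\T$ that are entire for $\alpha$, since Gaussian averages
show that they are weakly dense. The modular conjugation of $\Omega$ is $J$, because
$\Omega$ lies in the natural cone. Hence $B'=J\alpha_{i\pi}(B^*)J\in J\T J\subset\M'$
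satisfies $B'\Omega=B\Omega$. It follows that
$(B-B')\bar F\Omega=\bar F(B-B')\Omega=0$ for every limit point $\bar F$. Lemma
\ref{lem:ana} gives $(B-B')F\Omega=0$, so
\[
 BF\Omega=B'F\Omega=FB'\Omega=FB\Omega .
\]
As $\Omega$ is separating for $\M$, we conclude that $[B,F]=0$.

\emph{Step 2: Leaving the black hole.} Let $\bar I\subset(0,\eta/2)$ and $F\in\Ra(I)$.
For $\sup I<\tau<\eta/2$, the limit points of $F_\delta(\tau)$ lie in $\F_+$. They
commute with $\T$ by definition, and with $J\T J$ because $J\F_+J=\F_-$. By Step 1,
$\T$ commutes with $\Ra((0,\eta/2))$.

\emph{Step 3: Reaching the wall.} Let $\sigma_*\in[\eta/2,\pi/2]$ be maximal such that
$\T$ commutes with $\Ra((0,\sigma_*))$, and suppose that $\sigma_*<\pi/2$. The point
$z=(\eta/4,\sigma_*)$ lies in $\mathcal W$ and satisfies $0<q(z)<q(0,\sigma_*)$. So for
some $t$ it lies on the arc $b_t(\{0\}\times(0,\sigma_*))$ of $\Gamma_t$. Let $O$ be
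the double cone spanned by this arc. Then $\{\tau\}\times\bar I\subset O$ for a small
interval $I\ni\sigma_*$ and all $\tau$ near $\eta/4$.

Let $F\in\Ra(I)$. By Lemma \ref{lem:loc} and \eqref{eq:alpha}, the limit points of
$F_\delta(\tau)$ lie in $\alpha_t(\Ra((0,\sigma_*)))$. This algebra commutes with $\T$,
since $\T$ is $\alpha$-invariant, and with $J\T J\subset\M'$. By Step 1, $\T$ commutes
with $\Ra(I)$. By additivity, this contradicts the maximality of $\sigma_*$. Hence
$\sigma_*=\pi/2$, and $\T\subset\M\cap\M'=\C1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}:]
\emph{Step 1: Late observables commute with the interior.} Let $A\in\Ra(I_0)$ with
$\bar I_0\subset(0,\pi/2)$, and fix $0<\sigma_0<\inf I_0$. The arc of $\Gamma_t$ from
$(0,-2\eta)$ to $b_t(0,\sigma_0)$ spans the double cone
\[
 O_t=\big\{-2\eta<\sigma\pm\tau<2\arctan\big(e^{\pm t}\tan\tfrac{\sigma_0}2\big)
 \text{ for both signs}\big\}.
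\]
For large $t$ it contains the region $|\sigma|<\tau\le\eta/2$. The operator
$\alpha^0_t(A)$ is localized on $\Gamma_t$ beyond this arc, so it commutes with
$\Ra(O_t)$. By Lemma \ref{lem:loc} and \eqref{eq:alpha}, $\alpha_t(A)$ commutes with
$\F_+$ for large $t$. In the same way, $\alpha_{-t}(A)$ commutes with $\F_-$ for large
$t$.

\emph{Step 2: Weak limits.} Normalize $\Omega$, and define the unitary group $e^{itL}$
by $e^{itL}A\Omega=\alpha_t(A)\Omega$. Let $S$ be the weak limit of $e^{it_nL}$ along
some sequence $t_n\to+\infty$. As $\Omega$ is cyclic for $\M'$, the weak limits
$\Theta_\pm(A)=\lim_n\alpha_{\pm t_n}(A)\in\M$ exist for all $A\in\M$, and
\[
 \Theta_+(A)\Omega=SA\Omega,\qquad\Theta_-(A)\Omega=S^*A\Omega .
\]
These formulas show that $\Theta_\pm$ are strongly continuous on bounded sets. By Step
1 and Kaplansky's density theorem, $\Theta_\pm(\M)$ commutes with $\F_\pm$.

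The operators $S$, $S^*$ and $e^{itL}$ belong to the abelian von Neumann algebra
generated by $L$. Hence the maps $\Theta_+$, $\Theta_-$ and $\alpha_t$ commute with
each other, and so
\[
 \Theta_+\Theta_-(A)=\Theta_-\Theta_+(A)\in\T=\C1 .
\]
Thus $SS^*$ has range $\C\Omega$. Since $S\Omega=S^*\Omega=\Omega$, the operator $S$ is
the projection onto $\Omega$.

All weak limits of $e^{itL}$ as $t\to+\infty$ therefore equal this projection, and by
taking adjoints so do those as $t\to-\infty$. Consequently $\alpha_t(A)\to\omega(A)1$
weakly for every $A\in\M$. This family is bounded, so it converges in every normal
state.
\end{proof}

\subsection{Collapse}

It remains to show that the states produced by a collapse stay in a compact set as the
cut-off is removed.

\begin{proof}[Proof of Theorem~\ref{thm:haw}:]
\emph{Step 1: Reduction to the eternal black hole.} Let $\chi_\delta$ be the vector
obtained as follows. Evolve $\psi$ along the constant surfaces from $\Sigma_{\tau_0}$
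to $\Sigma_\eta$ on the collapse background, and then back to $\Sigma_0$ with the
metric $h$. This vector does not depend on $t$.

The two backgrounds agree in the region swept by the linear path from $\Sigma_\eta$ to
$\max(\eta,\Gamma_t)$. Applying Lemma \ref{lem:cons} i) once on each background gives
\[
 \psi_{\delta,t}=U'\,U_\delta(\Gamma_t)\chi_\delta+O(\delta^{3/4}),
\]
where $U'$ belongs to the linear path from $\Gamma_t$ to $\max(\eta,\Gamma_t)$. For
large $t$, that path fixes a neighbourhood of $b_t(\{0\}\times\bar I)$. By Lemma
\ref{lem:cons} ii), $U'$ commutes with $\alpha^0_t(A)$. Hence
\begin{equation}\label{eq:red}
 \langle\psi_{\delta,t},\alpha^0_t(A)\psi_{\delta,t}\rangle
 =\langle\chi_\delta,U_\delta(\Gamma_t)^*\alpha^0_t(A)U_\delta(\Gamma_t)
 \chi_\delta\rangle+O(\delta^{3/4}).
\end{equation}

\emph{Step 2: Compactness.} Let $k$ be one of the families $\tilde c(\tau,\cdot)$ with
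$\tau_0\le\tau\le\eta$, or $c(\tau,\cdot)$ with $0\le\tau\le\eta$. Lemma
\ref{lem:nelson} iii), applied to $2k$, gives a constant $C_0$ with
\[
 E[k]:=H_0+\sV_\delta[k]+C_0\ge\tfrac12H_0+1 .
\]
Let $k'$ be another of these families, or the $\tau$-derivative of one. For large
$\Lambda$, the same lemma applies to $\Lambda k\mp k'$ and yields
$\pm\sV_\delta[k']\le CE[k]$.

In the Schr\"odinger picture, the $\tau$-derivative of the expectation of $E[k]$ is the
expectation of $\sV_\delta[\partial_\tau k]$. By Gronwall's lemma, the energy grows by
a bounded factor during each of the two evolutions that define $\chi_\delta$. It also
changes by a bounded factor when we pass from $\tilde c$ to $c$ at $\tau=\eta$.

If $\psi$ is a polynomial in finitely many modes, its initial energy is bounded
uniformly in $\delta$ by Lemma \ref{lem:nelson} i). Then
$\langle\chi_\delta,H_0\chi_\delta\rangle\le C$. Since $H_0$ has compact resolvent,
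$\{\chi_\delta\}$ is relatively compact. By density and unitarity, this holds for every
$\psi$.

\emph{Step 3.} For bounded families of operators, weak convergence is uniform on
compact sets of vectors. By Lemma \ref{lem:kill} and \eqref{eq:alpha}, the right-hand
side of \eqref{eq:red} equals $\langle\chi_\delta,\alpha_t(A)\chi_\delta\rangle+o(1)$
as $\delta\to0$. By Theorem \ref{thm:mix}, this expectation tends to $\omega(A)$ as
$t\to\infty$, uniformly in $\delta$.
\end{proof}

\end{document}
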